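\documentclass{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Roman{introtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{problem*}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\hC}{\widehat{\C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\hol}{\operatorname{hol}}
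\newcommand{\trace}{\operatorname{trace}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\cmcone}{\mbox{CMC-$1$}}

\title[Closed CMC-1 surfaces with prescribed holonomy]{Closed mean curvature one surfaces\\ with prescribed holonomy\\ in hyperbolic and de Sitter $3$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the period problem for closed surfaces of constant mean curvature one (\cmcone) in hyperbolic $3$-manifolds. A representation in $\PSL_2\C$ of the fundamental group of a closed orientable surface of genus at least two admits an equivariant \cmcone{} immersion into $H^3$ if and only if it is non-elementary and lifts to $\SL_2\C$. Hence a map from such a surface to a complete oriented hyperbolic $3$-manifold is homotopic to a \cmcone{} immersion if and only if the image of the fundamental group is non-abelian.

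Each of these homotopy classes contains a sequence of \cmcone{} immersions whose areas tend to infinity, whose conformal types are dense in moduli space, and which equidistribute if the manifold is closed. The same representations also admit infinitely many equivariant \cmcone{} faces in de Sitter $3$-space $S^3_1$.
\end{abstract}
\maketitle

\section*{Introduction}

A holomorphic immersion $F$ of a Riemann surface into $\SL_2\C$ is \emph{null} if $F^{-1}dF$ is nilpotent at every point. Such a curve carries two surfaces of constant mean curvature one (\cmcone),
\[
 FF^*\ \text{ in }\ H^3=\SL_2\C/\SU_2,\qquad
 Fe_3F^*\ \text{ in }\ S^3_1=\SL_2\C/\SU_{1,1},
\]
where $e_3=\operatorname{diag}(1,-1)$. The first is an immersion \cite{Br,UY}. The second, apart from one degenerate case, is spacelike off a singular set and is called a \emph{\cmcone{} face} \cite{AA,Fu}. Locally there are no other \cmcone{} surfaces, so the global theory is governed by the periods of $F$.

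Fujimori, Rossman, Umehara, Yamada and Yang \cite{FRUYY} described the ends of complete \cmcone{} faces, and concluded with a question about surfaces without ends. Neither $H^3$ nor $S^3_1$ contains a compact spacelike \cmcone{} immersion, and they asked whether $S^3_1$ contains a compact \cmcone{} face. We study the period problem for surfaces without ends in its general form, where the periods are prescribed isometries of the ambient space.

Let $M$ be a closed oriented surface of genus $\gamma\ge2$ with universal cover $\widetilde M$, and let $\rho\colon\pi_1(M)\to\PSL_2\C$ be a homomorphism. A \emph{closed \cmcone{} surface with holonomy $\rho$} is a $\rho$-equivariant \cmcone{} immersion $\widetilde M\to H^3$. Its area and conformal type are those of the induced metric on $M$. \emph{Closed \cmcone{} faces with holonomy $\rho$} are defined in the same way, with $S^3_1$ as the target. Recall that $\rho$ is \emph{elementary} if it fixes a point of $H^3\cup\partial H^3$ or preserves a geodesic. Our main result is the following:

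\begin{introtheorem}\label{thm:main}
A homomorphism $\rho\colon\pi_1(M)\to\PSL_2\C$ is the holonomy of a closed \cmcone{} surface if and only if it is non-elementary and lifts to $\SL_2\C$. In that case there is a sequence of closed \cmcone{} surfaces with holonomy $\rho$ such that
\begin{enumerate}
\item their areas tend to infinity,
\item their principal curvatures tend to $1$ uniformly, and
\item their conformal types are dense in the moduli space of genus $\gamma$.
\end{enumerate}
\end{introtheorem}

The representation need not be discrete or faithful, and the surfaces have no branch points. The case of discrete image gives:

\begin{introtheorem}\label{thm:manifold}
Let $N$ be a complete oriented hyperbolic $3$-manifold. A continuous map $M\to N$ is homotopic to a \cmcone{} immersion if and only if the image of $\pi_1(M)$ in $\pi_1(N)$ is non-abelian. Each such homotopy class contains a sequence as in Theorem~\ref{thm:main}. If $N$ is closed, the unit normals of these surfaces become equidistributed in the unit tangent bundle of $N$.
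\end{introtheorem}

Since $\pi_1(M)$ maps onto a free group of rank two, \emph{every closed hyperbolic $3$-manifold contains infinitely many closed immersed \cmcone{} surfaces of every genus $\gamma\ge2$}. The Gauss equation excludes spheres and forces tori to be horospherical. It also shows that $1$ is the least mean curvature for which the areas can be unbounded: mean curvature $H\in[0,1)$ implies area at most $4\pi(\gamma-1)/(1-H^2)$.

The proof treats both projections of $F$ at once, and in de Sitter space it yields:

\begin{introtheorem}\label{thm:desitter}
A non-elementary homomorphism $\rho\colon\pi_1(M)\to\PSL_2\C$ is the holonomy of a closed \cmcone{} face if and only if it lifts to $\SL_2\C$. In that case it is the holonomy of infinitely many non-congruent ones.
\end{introtheorem}

Some elementary representations also occur in $S^3_1$ (Remark~\ref{rem:dual}). We do not classify them. In particular the trivial representation, which is the case asked about in \cite{FRUYY}, is not treated here.

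Closed surfaces with $|H|<1$ were parametrized by the tangent bundle of Teichm\"uller space by Gon\c{c}alves and Uhlenbeck \cite{GU} and by Huang, Lucia and Tarantello \cite{HLT}. Tarantello \cite{Ta} and Tarantello and Trapani \cite{TT} reached $H=1$ by a blow-up analysis. In these works the conformal data are given and the holonomy is not controlled. Min-max theory \cite{ZZ} provides a \cmcone{} surface in any closed $3$-manifold, but does not prescribe its homotopy class. Theorem~\ref{thm:manifold} may be compared with Traizet's minimal surfaces of fixed genus and unbounded area in flat $3$-tori \cite{Tr}. For holomorphic curves in $\SL_2\C$ which are not required to be null, the monodromy problem is studied in \cite{BDHH} and \cite{LM}.

The condition in Theorem~\ref{thm:main} is the one by which Gallo, Kapovich and Marden \cite{GKM} characterized the holonomies of complex projective structures. The hyperbolic end of such a structure contains surfaces of constant Gaussian curvature \cite{La}, and surfaces of constant mean curvature slightly less than $1$ \cite{MP}. The latter escape to infinity as $H\to1$. We find surfaces with $H=1$ by using projective structures whose Schwarzian derivative is very large and points in a suitable direction.

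Section~\ref{sec:prelim} fixes notation and proves the necessary conditions. In Section~\ref{sec:large} we show that a null curve with large Hopf differential has the same holonomy as a projective structure whose Schwarzian derivative is nearly proportional to that differential, and we invert this correspondence. Section~\ref{sec:projective} shows that the Schwarzian derivatives of projective structures with a given holonomy go to infinity in every direction. In Section~\ref{sec:gauss} we construct the families of secondary Gauss maps which the inversion requires. The three theorems are proved in Section~\ref{sec:proofs}. Appendix~\ref{app:jacobi} contains a lemma of Montiel and Ros.

\section{Preliminaries}\label{sec:prelim}

We write $\hC=\C\cup\{\infty\}$, and $A\star w$ for the M\"obius action of a matrix $A$. The letter $\U$ stands for either $\PSU_2$ or $\PSU_{1,1}$, and $\mathfrak u$ for its Lie algebra. We regard $\mathfrak{sl}_2\C=\mathfrak u\oplus i\mathfrak u$ as the space of holomorphic vector fields on $\hC$.

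\subsection*{The representation formula}
For a holomorphic null immersion $F$ we write
\[
 F^{-1}dF=\begin{pmatrix}g&-g^2\\1&-g\end{pmatrix}\omega .
\]
The meromorphic function $g$ is the \emph{secondary Gauss map}, and $\omega\,dg$ is the \emph{Hopf differential}.

\begin{fact}[{\cite{Br,UY,Fu}, \cite[Section 1]{FRUYY}}]\label{fact:rep}
The map $FF^*$ is a conformal \cmcone{} immersion into $H^3$. Its principal curvatures are $1\pm\kappa$ and its Gaussian curvature is $-\kappa^2$, where
\begin{equation}\label{eq:forms}
 ds^2=(1+|g|^2)^2|\omega|^2,\qquad \kappa=\frac{2|\omega\,dg|}{ds^2}.
\end{equation}
If $g$ is not constant, then $Fe_3F^*$ is a \cmcone{} face with singular set $\{|g|=1\}$.

Conversely, a \cmcone{} immersion into $H^3$ {\rm(}resp.\ a \cmcone{} face{\rm)} defined on a simply connected surface is the projection of a null immersion $F$, holomorphic for a complex structure compatible with the induced metric. This $F$ is unique up to right multiplication by $\SU_2$ {\rm(}resp.\ $\SU_{1,1}${\rm)}.
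\end{fact}

\begin{definition}
A \emph{$\U$-datum} $(J,Q,g,\sigma)$ consists of a complex structure $J$ on the oriented surface $M$, a holomorphic $2$-differential $Q\ne0$ on $X=(M,J)$, a homomorphism $\sigma\colon\pi_1(M)\to\U$, and a non-constant $\sigma$-equivariant holomorphic map $g\colon\widetilde X\to\hC$ whose ramification divisor is the divisor of $Q$.
\end{definition}

For a $\U$-datum, the form
\begin{equation}\label{eq:alpha}
 \alpha=\begin{pmatrix}g&-g^2\\1&-g\end{pmatrix}\frac{Q}{dg}
\end{equation}
is holomorphic and nowhere zero, and $\tau^*\alpha=\sigma(\tau)\alpha\sigma(\tau)^{-1}$ for $\tau\in\pi_1(M)$. For $t>0$, let $F$ solve $F^{-1}dF=t\alpha$. It is a null immersion with Hopf differential $tQ$. Since $(F\circ\tau)\sigma(\tau)$ solves the same equation, there is a homomorphism $\rho$ with
\begin{equation}\label{eq:equiv}
 F\circ\tau=\rho(\tau)F\sigma(\tau)^{-1}\qquad\text{in }\PSL_2\C .
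\end{equation}
We call $F$ the \emph{null curve of the datum at scale $t$}, and $\rho$ its \emph{holonomy}. Changing the initial value of $F$ conjugates $\rho$. The projection of $F$ is a closed \cmcone{} surface with holonomy $\rho$ if $\U=\PSU_2$, and a closed \cmcone{} face with holonomy $\rho$ if $\U=\PSU_{1,1}$.

We shall also use spinors. Let $L$ be a square root of the canonical bundle $K$ of $X$. A nowhere zero, nilpotent, holomorphic form $\alpha$ on $\widetilde X$ can be written as
\begin{equation}\label{eq:spinor}
 \alpha v=\det(v,e)\,e\qquad(v\in\C^2),
\end{equation}
where $e$ is a nowhere zero holomorphic section of $\C^2\otimes L$ over $\widetilde X$, unique up to sign. For \eqref{eq:alpha} we have $e=\sqrt{Q/dg}\;{}^t(g,1)$, and so
\begin{equation}\label{eq:wronskian}
 \det(de,e)=Q .
\end{equation}

\subsection*{Restrictions on the holonomy}

\begin{lemma}\label{lem:lift}
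The holonomy of a closed \cmcone{} surface or face lifts to $\SL_2\C$.
\end{lemma}

\begin{proof}
Take $F$ as in Fact~\ref{fact:rep}. The deck transformations are holomorphic, so the uniqueness of $F$ gives \eqref{eq:equiv} for some homomorphism $\sigma$. Write $F^{-1}dF$ as in \eqref{eq:spinor}. Exactly one of the two matrices $\tilde\sigma(\tau)$ above $\sigma(\tau)$ satisfies $\tau^*e=\tilde\sigma(\tau)e$. This choice makes $\tilde\sigma$ a homomorphism. Then $\tau\mapsto(F\circ\tau)\tilde\sigma(\tau)F^{-1}$ is a homomorphism lifting $\rho$.
\end{proof}

\begin{lemma}\label{lem:nonelem}
The holonomy of a closed \cmcone{} surface is non-elementary.
\end{lemma}

\begin{proof}
Suppose that $\rho$ preserves a point or a geodesic of $H^3$. The distance from that set descends to $M$ and has a maximum $r>0$. There the surface touches a sphere or a tube from the inside. Its mean curvature is then at least $\coth r$ or $(\coth r+\tanh r)/2$ in absolute value, and both numbers exceed $1$.

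Suppose that $\rho$ fixes a point of $\partial H^3$, with Busemann function $b$. Let $c$ be the inner product of $\nabla b$ with the mean curvature vector, which is a unit normal. The Hessian of $b$ in $H^3$ is $\langle\ ,\ \rangle-db^2$, so on the surface
\[
 \Delta b=2-(1-c^2)+2c=(1+c)^2 .
\]
The form $db$ descends to $M$, so the left-hand side has integral zero. Thus $c=-1$, and the surface lies in a horosphere. Then $M$ is flat, contrary to $\gamma\ge2$.
\end{proof}

\subsection*{Projective structures}
Let $\T$ be the Teichm\"uller space of $M$, and $\Q\to\T$ the bundle of holomorphic $2$-differentials. For $X\in\T$, let $P_X$ be the Schwarzian derivative of the uniformizing map from $\widetilde X$ to the disk. A \emph{projective structure} on $X$ is given by a locally injective holomorphic map $D\colon\widetilde X\to\hC$ which is equivariant under a homomorphism to $\PSL_2\C$. We record it by the point $(X,\phi)\in\Q$ with
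\[
 S(D)=P_X-2\phi ,
\]
where $S$ denotes the Schwarzian derivative. This point determines the conjugacy class $\hol(X,\phi)$ of the homomorphism.

Families of tensors and maps will be called continuous if they are continuous in the $C^\infty$ topology on compact sets. Local holomorphic coordinates can be chosen to depend continuously on $J$, and $P_X$ depends continuously on $J$ as well \cite{EE,ES}.

\begin{definition}
A point $s_0\in\Q$ is \emph{$\U$-flexible} if there is a continuous family of $\U$-data $(J_s,Q_s,g_s,\sigma_s)$, defined for all $s$ in a neighborhood of $s_0$ in $\Q$, such that $(J_s,Q_s)$ represents $s$.
\end{definition}

\section{Null curves with large Hopf differential}\label{sec:large}

Flat connections with a large nilpotent term are known to be governed by a secondary $2$-differential; see Schulz \cite{Sc} for the growth of their traces. We need an exact statement about the holonomy.

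\begin{proposition}\label{prop:convert}
Let $s_0$ be $\U$-flexible. Suppose that $(X_k,\phi_k)\in\Q$ and $t_k\to+\infty$ satisfy $(X_k,\phi_k/t_k)\to s_0$. Then there are points $s_k\to s_0$ such that, for large $k$, the null curve of the datum $s_k$ at scale $t_k$ has holonomy $\hol(X_k,\phi_k)$.
\end{proposition}

\begin{proof}
Let $B$ be a small closed ball about $s_0$ in a chart of $\Q$. We first choose a continuous family of smooth $\sigma_s$-equivariant maps $h_s\colon\widetilde M\to\hC$ $(s\in B)$ such that $h_s(x)\ne g_s(x)$ for all $x$. Over a small disk in $M$ a constant map, extended by equivariance, will do. Each set $\hC\setminus\{g_s(x)\}$ is an affine line in a M\"obius invariant way, so these local choices can be averaged by a partition of unity. (For $\U=\PSU_2$ one may take $h_s=-1/\bar g_s$.)

Let $F$ be the null curve of the datum $s$ at scale $t=1/\epsilon$, and set
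\[
 D=F\star h_s .
\]
By \eqref{eq:equiv}, $D$ is equivariant under the holonomy of $F$. We show that it defines a projective structure for small $\epsilon$, and compute its Schwarzian derivative.

Let $z$ be a local $J_s$-holomorphic coordinate, and write $Q_s=q\,dz^2$. Trivialize $L$ by $\sqrt{dz}$, so that the spinor $e$ of \eqref{eq:alpha} becomes a $\C^2$-valued function. Let $n$ be the vector representing $h_s$ with $\det(n,e)=1$. By \eqref{eq:spinor} and \eqref{eq:wronskian},
\[
 \alpha n=e\,dz,\qquad \alpha e=0,\qquad dn=a\,n+b\,e,\qquad de=-a\,e+q\,n\,dz ,
\]
where the $1$-forms $a$ and $b$ depend continuously on $s$ and do not depend on $t$. Hence $y=Fn$ and $\hat y=Fe$ satisfy $\det(y,\hat y)=1$ and
\begin{equation}\label{eq:system}
 dy=a\,y+t(dz+\epsilon b)\,\hat y,\qquad d\hat y=-a\,\hat y+q\,y\,dz .
\end{equation}
Since $D=y_1/y_2$, this gives
\begin{equation}\label{eq:dD}
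 dD=-t\,(dz+\epsilon b)/y_2^2 ,
\end{equation}
and a similar formula holds for $1/D$.

The form $b=\det(n,dn)$ is unaffected by the action of $\sigma_s$, and it is multiplied by the same factor as $dz$ under a change of coordinate. So for $s\in B$ and $0\le\epsilon\le\epsilon_0$, with $\epsilon_0$ small, there is a complex structure $J_{s,\epsilon}$ on $M$ whose $(1,0)$-forms are the multiples of $dz+\epsilon b$. It is continuous in $(s,\epsilon)$, and $J_{s,0}=J_s$. For $\epsilon>0$, formula \eqref{eq:dD} says that $D$ is $J_{s,\epsilon}$-holomorphic and locally injective. Thus $D$ defines a projective structure $(X_{s,\epsilon},\phi_{s,\epsilon})$ with the same holonomy as $F$.

Choose $J_{s,\epsilon}$-holomorphic coordinates $\zeta$, continuous in $(s,\epsilon)$, and take for $z$ their value at $\epsilon=0$. Write $dz+\epsilon b=\lambda^2d\zeta$, with $\lambda=1$ at $\epsilon=0$, and set
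\[
 Y=y/\lambda,\qquad A=a(\partial_\zeta)-\partial_\zeta\log\lambda .
\]
Then \eqref{eq:system} gives
\[
 \partial_\zeta Y=AY+t\lambda\hat y,\qquad
 \partial_\zeta(\lambda\hat y)=-A\lambda\hat y+\lambda^2z_\zeta\,q\,Y ,
\]
and therefore $Y_{\zeta\zeta}=(t\lambda^2z_\zeta q+A_\zeta+A^2)Y$. On the other hand $D_\zeta=-t/Y_2^2$, so that $S_\zeta(D)=-2(Y_2)_{\zeta\zeta}/Y_2$. We conclude that
\[
 \epsilon\,\phi_{s,\epsilon}
 =\lambda^2z_\zeta\,q\,d\zeta^2+\epsilon\Bigl((A_\zeta+A^2)\,d\zeta^2+\tfrac12P_{X_{s,\epsilon}}\Bigr).
\]
The right-hand side does not involve $F$. It is continuous up to $\epsilon=0$, where it equals $Q_s$. Hence
\[
 \Psi_\epsilon(s):=(X_{s,\epsilon},\epsilon\,\phi_{s,\epsilon})
\]
defines continuous maps $B\to\Q$ which converge uniformly to the inclusion as $\epsilon\to0$.

Put $p_k=(X_k,\phi_k/t_k)$. For large $k$ the map $s\mapsto s-\Psi_{1/t_k}(s)+p_k$, computed in the chart, sends $B$ into itself. By Brouwer's theorem it has a fixed point $s_k$. Then $\Psi_{1/t_k}(s_k)=p_k$, so $s_k\to s_0$, and the projective structure attached to the datum $s_k$ at scale $t_k$ is $(X_k,\phi_k)$.
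\end{proof}

\section{Projective structures with prescribed holonomy}\label{sec:projective}

Baba and Gupta \cite{BG} proved that the conformal types of the projective structures with a given holonomy are dense in moduli space. We need to control the direction of the Schwarzian derivative as well. We do so by a direct construction with hypergeometric equations.

\begin{theorem}\label{thm:dense}
Let $\rho$ be non-elementary and liftable to $\SL_2\C$, and let $(X,Q)\in\Q$ with $Q\ne0$. Then there are $(X_k,\phi_k)\in\Q$, numbers $t_k\to+\infty$, and orientation preserving diffeomorphisms $\psi_k$ of $M$ such that
\[
 (X_k,\phi_k/t_k)\longrightarrow(X,Q),\qquad \hol(X_k,\phi_k)=[\rho\circ(\psi_k)_*].
\]
\end{theorem}

We use two known results.

\begin{fact}[{\cite[Part A]{GKM}}]\label{fact:GKM}
If $\rho$ is non-elementary, then $M$ has a decomposition into pairs of pants such that $\rho$ maps the fundamental group of each of them isomorphically onto a Schottky group.
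\end{fact}

In particular, $\rho$ is irreducible with trivial centralizer on each pair of pants. It is also loxodromic on each curve of the decomposition, that is, the trace does not lie in $[-2,2]$.

\begin{fact}[\cite{HM}, \cite{FLP}]\label{fact:HM}
For each $X\in\T$, taking the vertical foliation is a homeomorphism from the non-zero holomorphic $2$-differentials on $X$ onto the space of measured foliations of $M$. Every orbit of the mapping class group in the space of projective measured foliations is dense.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
The set of points $(X,Q)$ for which the conclusion holds is closed and invariant under the mapping class group. By Fact~\ref{fact:HM}, we may therefore assume that the vertical foliation of $Q$ is a combination, with positive weights, of all the curves $c$ of the decomposition in Fact~\ref{fact:GKM}. Each $c$ is then the core of a flat cylinder. For some $r>1$, these cylinders contain disjoint annuli $\{1/r<|\zeta|<r\}$ on which
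\[
 Q=\frac{\ell_c^2}{4}\,\frac{d\zeta^2}{\zeta^2}\qquad(\ell_c>0).
\]
Put $\zeta'=1/\zeta$. Cut $X$ along the circles $|\zeta|=1$, and cap the two sides with the disks $|\zeta|\le1$ and $|\zeta'|\le1$. Each pair of pants becomes a Riemann sphere $\Sigma$ with three marked points, the centers of three disjoint coordinate disks of radius $r$. The differential $Q$ extends to $\Sigma$ with double poles at these points.

\medskip\noindent\emph{Step 1: The pairs of pants.}
Fix a lift $\tilde\rho$ of $\rho$, and choose $\vartheta_c\in\C$ with $\trace\tilde\rho(c)=-2\cos\pi\vartheta_c$. Since $\rho(c)$ is loxodromic, $\vartheta_c\notin\R$. For $k=1,2,\dots$ choose
\begin{equation}\label{eq:theta}
 \theta_c=\theta_c(k)\in\vartheta_c+2\Z\qquad\text{with}\qquad\theta_c/k\to\ell_c .
\end{equation}
A $2$-differential on $\Sigma$ with at most double poles at the marked points is determined by its three leading coefficients, which are arbitrary. Let $Q_k$ be the one with leading coefficients $\theta_c^2/4$. Then $Q_k/k^2\to Q$.

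Let $P_\Sigma$ be the Schwarzian derivative of the uniformizing map of the thrice punctured sphere. At each puncture it has the form $\bigl(\frac1{2z^2}+O(\frac1z)\bigr)dz^2$. We give the punctured sphere the projective structure
\begin{equation}\label{eq:hypergeom}
 S(D)=P_\Sigma-2Q_k .
\end{equation}
Place the punctures at $0,1,\infty$. Then $D$ is a ratio of solutions of $y''+\frac12S_z(D)y=0$. This equation has monodromy in $\SL_2\C$, and the traces around the three punctures are the numbers $-2\cos\pi\theta_c=\trace\tilde\rho(c)$. An irreducible pair $A,B\in\SL_2\C$ is determined up to conjugacy by the traces of $A$, $B$ and $AB$. So the holonomy of \eqref{eq:hypergeom} is conjugate to the restriction of $\rho$, for every $k$.

\medskip\noindent\emph{Step 2: The punctures.}
Consider one coordinate disk, and write $\theta=\theta_c$. We claim that, after decreasing $r>1$, there is for large $k$ a coordinate $\xi=\xi_k$ on $|\zeta|<r$ such that
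\begin{equation}\label{eq:xi}
 \xi^{\theta}\text{ solves \eqref{eq:hypergeom}},\qquad \xi_k/\zeta\to1\text{ uniformly}.
\end{equation}
Write $Q_k=\frac{\theta^2}{4}p_k(\zeta)\,d\zeta^2/\zeta^2$, where $p_k(0)=1$ and $p_k\to1$, and set
\[
 x=\zeta\exp\int_0^\zeta\bigl(\sqrt{p_k}-1\bigr)\frac{d\zeta}{\zeta},\qquad w=\log x .
\]
Then $x/\zeta\to1$ and $Q_k=\frac{\theta^2}{4}dw^2$. In the coordinate $w$, the linear equation belonging to \eqref{eq:hypergeom} is
\[
 y_{ww}=\Bigl(\frac{\theta^2}{4}+V_k(x)\Bigr)y,\qquad
 V_k=-\frac{P_\Sigma-S(w)}{2\,dw^2}.
\]
The functions $V_k$ are holomorphic, vanish at $x=0$, and are bounded uniformly in $k$ on a disk of radius greater than $1$. We look for solutions $y_\pm=e^{\pm\theta w/2}a^\pm(x)$ with $a^\pm=1+\sum_{m\ge1}a^\pm_mx^m$. The equation becomes
\begin{equation}\label{eq:recursion}
 m(m\pm\theta)\,a^\pm_m=(V_ka^\pm)_m\qquad(m\ge1).
\end{equation}
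Treating $m\le|\theta|/2$ and $m>|\theta|/2$ separately, we find
\[
 |m(m\pm\theta)|\ge\tfrac12|\theta|\min\{1,|\Im\vartheta_c|\}.
\]
By the Cauchy estimates, the $V_k$ are bounded in the Banach algebra of power series with norm $\sum|a_m|R^m$, for some $R>1$. In this algebra \eqref{eq:recursion} has the form $a^\pm=1+T_\pm a^\pm$ with $\|T_\pm\|=O(1/k)$. So it has solutions, and $a^\pm\to1$. Now $\xi=x\,(a^+/a^-)^{1/\theta}$ satisfies $\xi^\theta=y_+/y_-$, which proves \eqref{eq:xi}.

\medskip\noindent\emph{Step 3: Gluing.}
Cut $\widetilde X$ along the lifts of the curves $c$. By Step 1, each component has a unique solution of \eqref{eq:hypergeom} which is $\rho$-equivariant under the stabilizer of the component. This solution extends over the lifted punctured caps.

Fix a lift $\tilde c$ of $c$, and let $D$ and $D'$ be the solutions on its two sides. Let $\xi$ and $\xi'$ be the coordinates \eqref{eq:xi} on these sides. Fix branches with $\log\zeta+\log\zeta'=0$ along $\tilde c$; they determine branches of $\log\xi$ and $\log\xi'$. A generator of the stabilizer of $\tilde c$ adds $2\pi i$ to $\log\xi$ and $-2\pi i$ to $\log\xi'$. Choose a coordinate on $\hC$ in which its image under $\rho$ is multiplication by $e^{2\pi i\theta}$. As $|e^{2\pi i\theta}|\ne1$, only multiplications commute with this map. Hence
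\[
 D=C\,\xi^{\theta},\qquad D'=C'\,(\xi')^{-\theta}
\]
with non-zero constants $C,C'$ depending on $k$. The two maps agree under the identification
\begin{equation}\label{eq:glue}
 \log\xi+\log\xi'=\delta
\end{equation}
provided that $Ce^{\theta\delta}=C'$.

The numbers $\delta$ with this property form a coset of $2\pi i\theta^{-1}\Z$. By \eqref{eq:theta},
\[
 \theta^{-1}\Z+\Z=\theta^{-1}(\Z+\vartheta_c\Z),
\]
and $\Z+\vartheta_c\Z$ is a lattice in $\C$ which does not depend on $k$. So every point of $\C$ is within $O(1/k)$ of $\theta^{-1}\Z+\Z$. Whatever $C$ and $C'$ are, we can thus choose
\[
 \delta=2\pi i\,m_c+O(1/k),\qquad m_c\in\Z .
\]

Make such a choice for every $c$. Glue collars of adjacent components by \eqref{eq:glue} and by its translates under $\pi_1(M)$. The solutions fit together to a $\rho$-equivariant, locally injective holomorphic map. The quotient is a closed Riemann surface $X_k$ with a projective structure. It is obtained from the spheres $\Sigma$ by the identifications $\xi\xi'=e^{\delta}$, and these converge to the identifications $\zeta\zeta'=1$ which give $X$.

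Consequently there are diffeomorphisms $X\to X_k$ which equal the identity off the annuli and tend smoothly to the identity in the coordinates $\zeta$. We mark $X_k$ by them, so that $X_k\to X$ in $\T$. This marking differs from the one given by \eqref{eq:glue} by $|m_c|$ Dehn twists about each $c$. The holonomy is therefore $\rho\circ(\psi_k)_*$, with $\psi_k$ a product of Dehn twists. Finally, on each pair of pants,
\[
 \phi_k=Q_k+\tfrac12(P_{X_k}-P_\Sigma),
\]
and the last term stays bounded. Thus $(X_k,\phi_k/k^2)\to(X,Q)$.
\end{proof}

\section{Deformations of the secondary Gauss map}\label{sec:gauss}

It remains to find flexible points. For $\U=\PSU_2$, this amounts to finding metrics of curvature $1$ with cone angle $4\pi$ at the zeros of $Q$, for an open set of $(X,Q)$ with simple zeros. In this section we replace $\PSU_{1,1}$ by its conjugate $\PSL_2\R$.

\subsection*{Two hyperelliptic examples}
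Each example below specifies a circle $\mathcal C\subset\hC$, an open arc $I\subset\mathcal C$, and orbifolds $O_0,\dots,O_{\gamma-1}$. Each $O_j$ is a sphere with cone points of order two, and is the quotient of a domain in $\hC$ by a subgroup of $\U$ preserving $\mathcal C$. The arc $I$ embeds in the regular part of every $O_j$, and there are $2\gamma+2$ cone points in all.

\begin{example}\label{ex:spherical}
For $\U=\PSU_2$, let $\mathcal C$ be the unit circle, $I=\{e^{it};0<t<\pi/2\}$, and $\Lambda=\{w\mapsto\pm w^{\pm1}\}$. Let $O_0$ and $O_1$ be copies of $\hC/\Lambda$, which has three cone points. Let the other $O_j$ be copies of $\hC/(w\sim-w)$, which has two.
\end{example}

\begin{example}\label{ex:real}
For $\U=\PSL_2\R$, let $\mathcal C=\R\cup\{\infty\}$ and $I=(1,2)$. Let $O_0$ be the quotient of $\C\setminus\{0\}$ by the group generated by $w\mapsto2w$ and $w\mapsto-1/w$; it has four cone points. Let the other $O_j$ be copies of the quotient of $\hC$ by the involution $\iota(w)=(w-2)/(w-1)$, which has two.
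\end{example}

Choose disjoint closed arcs $I_1,\dots,I_{\gamma-1}\subset I$. Slit $O_0$ and $O_j$ along $I_j$, and join them crosswise. The result is a Riemann sphere $O$. Choose a coordinate $x$ on it in which the cone points $a_1,\dots,a_{2\gamma+2}$ and the ends $b_1,\dots,b_{2\gamma-2}$ of the slits are finite, and set
\[
 X\colon\ y^2=\prod(x-a_i),\qquad Q=\prod(x-b_j)\,\frac{dx^2}{y^2}.
\]
The surface $X$ has genus $\gamma$, and we identify it with $M$. The differential $Q$ is holomorphic, with simple zeros at the $4\gamma-4$ points $p_j$ above the ends of the slits, and no others.

The local branches of $w$ lift to holomorphic maps from open subsets of $X$ to $\hC$. They are simply ramified at the $p_j$ and unramified elsewhere, and they differ by elements of $\U$ preserving $\mathcal C$. Analytic continuation gives a $\U$-datum $(J,Q,g,\sigma)$ with two properties:
\begin{enumerate}
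\item[(a)] all branch values of $g$ lie on $\mathcal C$;
\item[(b)] the image of $\sigma$ fixes no non-zero element of $\mathfrak{sl}_2\C$.
\end{enumerate}
To check (b), note that $\pi_1(X)$ is the index two subgroup of the orbifold group of $O$ formed by the even words in the loops about the cone points. In Example~\ref{ex:spherical} all three involutions of $\Lambda$ occur for such loops, so the image of $\sigma$ is $\Lambda$. In Example~\ref{ex:real} the image contains the squares of $w\mapsto2w$ and of $w\mapsto\iota(-1/w)=(2w+1)/(w+1)$, which are hyperbolic and have no common fixed point.

\subsection*{Infinitesimal rigidity}
Near a suitable lift of $p_j$ we write $g=w_j+z^2$ with $w_j\in I$.

\begin{lemma}\label{lem:rigid}
Let $g$ come from one of the two examples, and let $W$ be a holomorphic section of $g^*T\hC$ over $\widetilde X$. Suppose that
\begin{enumerate}
\item for each $\tau\in\pi_1(M)$, the difference $\sigma(\tau)^{-1}_*(W\circ\tau)-W$ is the pull-back of an element of $\mathfrak u$, and
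\item $W=\bigl(c_j+O(z^2)\bigr)\partial_w$ at the chosen lift of $p_j$, for some $c_j\in\C$.
\end{enumerate}
Then $W$ is the pull-back of an element of $\mathfrak{sl}_2\C$.
\end{lemma}

\begin{proof}
Away from the $p_j$ we use $w=g$ as a local coordinate, identify $W$ with its coefficient, and write ${}'=d/dw$. By (2), $W'$ is holomorphic in $z$ at $p_j$, and $W''$ has at most a simple pole there. By analytic continuation, it suffices to prove the assertion on some open set.

In Example~\ref{ex:spherical}, consider
\[
 u=\Re\Bigl(W'-\frac{2\bar wW}{1+|w|^2}\Bigr),
\]
the rate at which the flow of $W$ stretches the round metric. This flow preserves the curvature, so $\Delta u+2u=0$ for the pulled-back round metric. Elements of $\mathfrak u$ are Killing fields and contribute nothing to $u$. Hence $u$ descends to $X$, and it is smooth at the $p_j$. On the fourfold cover of $X$ defined by $\ker\sigma$, the map $g$ is single-valued, with all branch values on the equator. By Lemma~\ref{lem:MR}, $u$ agrees on an open set with a linear function on the unit sphere. Every linear function is the stretching rate of some $Y\in i\mathfrak u$. Then $W-Y$ is a local Killing field, and so belongs to $\mathfrak u$.

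In Example~\ref{ex:real} we adapt the argument which Faltings \cite{Fa} used in the unbranched case. At a point other than the $p_j$, let $E\in\mathfrak{sl}_2\C$ be the vector field with the same $2$-jet as $W$, and let $\bar E$ be its conjugate with respect to $\mathfrak{sl}_2\R$. The value of $E-\bar E$ at $w$ is $Z\,\partial_w$, where
\[
 Z=W-\overline W-\overline{W'}\,(w-\bar w)-\tfrac12\overline{W''}\,(w-\bar w)^2 .
\]
This construction commutes with $\PSL_2\R$, and it is unchanged when an element of $\mathfrak{sl}_2\R$ is added to $W$. The same is true of the $2$-differential $W'''dw^2$. By (1), the form $\eta=ZW'''\,dw$ is therefore well defined and smooth on $X\setminus\{p_j\}$. We have $\partial_{\bar w}Z=2(\Im w)^2\,\overline{W'''}$, and so
\[
 d\eta=2(\Im w)^2\,|W'''|^2\,d\bar w\wedge dw .
\]
Since $w_j$ is real, $w-\bar w=O(|z|^2)$ at $p_j$, and hence $Z=c_j-\bar c_j+O(|z|^2)$. The form $W'''dw=d(W'')$ is exact near $p_j$ and is $O(|z|^{-2})\,dz$. The integral of $\eta$ over $|z|=r$ is thus $O(r)$. Stokes' theorem gives $\int_Xd\eta=0$, that is, $W'''=0$.
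\end{proof}

\begin{proposition}\label{prop:flexible}
In both examples the point $(X,Q)$ is $\U$-flexible.
\end{proposition}

\begin{proof}
By (b), the space of homomorphisms $\pi_1(M)\to\U$ is a manifold of dimension $6\gamma-3$ near $\sigma$, on which $\U$ acts locally freely by conjugation \cite{Go}. Take a slice of dimension $6\gamma-6$ through $\sigma$, transverse to the orbit. Let $\xi=(\sigma',c)$ range over a neighborhood of $(\sigma,0)$ in the product of this slice with $\C^{4\gamma-4}$.

We choose $\sigma'$-equivariant smooth maps $g_\xi\colon\widetilde M\to\hC$, depending smoothly on $\xi$ and equal to $g$ at $(\sigma,0)$, such that
\[
 g_\xi=w_j+c_j+z^2
\]
near the chosen lift of each $p_j$. This is possible because equivariant maps are sections of the associated flat $\hC$-bundles, which vary smoothly with $\sigma'$, and local extensions of $g$ can be patched with cut-off functions. For $\xi$ near $(\sigma,0)$, the map $g_\xi$ is an orientation preserving local diffeomorphism away from the $p_j$. So it is holomorphic for a unique complex structure $J_\xi$, which agrees with $J$ near the $p_j$. We obtain a smooth map
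\begin{equation}\label{eq:forget}
 \xi\longmapsto[M,J_\xi,p_1,\dots,p_{4\gamma-4}]
\end{equation}
to the Teichm\"uller space of surfaces with $4\gamma-4$ marked points. Its source and target both have real dimension $14\gamma-14$.

Let $(\dot\sigma,\dot c)$ be in the kernel of its differential at $(\sigma,0)$, and let $\dot g$ be the corresponding variation of $g$. The infinitesimal Beltrami differential $\bar\partial\dot g/\partial g$ then equals $\bar\partial v$, where $v$ is a smooth vector field on $X$ which is holomorphic near the $p_j$ and vanishes at them. So $W=\dot g-dg(v)$ is holomorphic, and $W=\bigl(\dot c_j+O(z^2)\bigr)\partial_w$ at $p_j$. Differentiating the equivariance of $g_\xi$ gives
\[
 \sigma(\tau)_*^{-1}(W\circ\tau)-W=\bigl(\sigma(\tau)^{-1}\dot\sigma(\tau)\bigr)\circ g .
\]
By Lemma~\ref{lem:rigid}, $W=Y\circ g$ with $Y\in\mathfrak{sl}_2\C$. Hence $\sigma(\tau)^{-1}\dot\sigma(\tau)=\sigma(\tau)_*^{-1}Y-Y$. Taking the components in $\mathfrak u$, we see that $\dot\sigma$ is tangent to the orbit of $\sigma$. It is also tangent to the slice, so $\dot\sigma=0$. Now (b) gives $Y=0$, and then $\dot c=0$.

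Thus \eqref{eq:forget} is a local diffeomorphism. For $s\in\Q$ near $(X,Q)$ the zeros of the differential are simple, and they define a pointed surface depending continuously on $s$. Its preimage $\xi(s)$ under \eqref{eq:forget} provides the required family of data.
\end{proof}

\subsection*{Flexible points over a dense set of Riemann surfaces}
For assertion (3) of Theorem~\ref{thm:main} we need more flexible points. We parametrize $\PSU_2$-data by extension classes. These are the parameters of \cite{GU,Ta}; flat unitary bundles were used in this context by Pirola \cite{Pi}.

\begin{proposition}\label{prop:generic}
The $\PSU_2$-flexible points project to a dense subset of $\T$.
\end{proposition}

\begin{proof}
Fix a spin structure on $M$, and hence a square root $L$ of $K$ on each $X\in\T$. A class $\beta\in H^1(X,K^{-1})$ defines an extension
\[
 0\longrightarrow L^{-1}\longrightarrow V_\beta\longrightarrow L\longrightarrow0 .
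\]
Let $\mathcal E$ be the set of pairs $(X,\beta)$ for which $V_\beta$ is stable. It is open in the tangent bundle of $\T$. If $V_\beta$ is not stable, it has a line subbundle $L(-E)$ with $E$ effective of degree at most $\gamma-1$. Then $\beta$ lies in the kernel of $H^1(K^{-1})\to H^1(K^{-1}(E))$, which has dimension at most $\gamma-1$. For fixed $X$, such classes lie in an algebraic set of dimension at most $2\gamma-2<3\gamma-3$. Hence $\mathcal E$ is connected and projects onto $\T$.

By the Narasimhan--Seshadri theorem \cite{NS}, a rank two bundle with trivial determinant is stable if and only if it has a compatible irreducible flat $\SU_2$-connection $\nabla$, which is then unique. For $(X,\beta)\in\mathcal E$, the inclusion of $L^{-1}$ is a nowhere zero section $e$ of $V_\beta\otimes L$. Then $g=[e]$ and $Q=\det(\nabla e,e)$ form a $\PSU_2$-datum. Conversely, by \eqref{eq:spinor}, \eqref{eq:wronskian} and the proof of Lemma~\ref{lem:lift}, every $\PSU_2$-datum with irreducible $\sigma$ arises in this way.

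The flat Hermitian metric on $V_\beta$ solves an elliptic equation which, locally on $\mathcal E$, depends real-analytically on $(X,\beta)$. Its linearization is the Laplacian of $\nabla$ on trace-free Hermitian endomorphisms, which is invertible because $\nabla$ is irreducible. By the analytic implicit function theorem, the data form continuous families locally on $\mathcal E$, and
\[
 \Phi\colon\mathcal E\longrightarrow\Q,\qquad(X,\beta)\longmapsto(X,Q)
\]
is real-analytic. The two manifolds have the same dimension. The image of $\Phi$ contains an open set, by Proposition~\ref{prop:flexible} and the irreducibility of $\Lambda$. By Sard's theorem $\Phi$ has a regular point. Since $\mathcal E$ is connected, the regular points are dense. At each of them, a local inverse of $\Phi$ shows that the image point is flexible.
\end{proof}

\section{The period problem}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:desitter}]
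The conditions are necessary by Lemmas~\ref{lem:lift} and~\ref{lem:nonelem}. Conversely, let $\rho$ be non-elementary and liftable. By Proposition~\ref{prop:flexible} there is a $\U$-flexible point $s_0=(X,Q)$. Apply Theorem~\ref{thm:dense} to $s_0$, and then Proposition~\ref{prop:convert}. We obtain $s_k\to s_0$ and $t_k\to\infty$ such that the null curve $F_k$ of the datum $s_k$ at scale $t_k$ has holonomy conjugate to $\rho\circ(\psi_k)_*$. After multiplying $F_k$ on the left by a constant and composing it with a lift of $\psi_k^{-1}$, the holonomy is $\rho$.

For $\U=\PSU_{1,1}$, the maps $F_ke_3F_k^*$ are closed \cmcone{} faces with holonomy $\rho$. The $L^1$-norms over $M$ of their Hopf differentials $t_kQ_{s_k}$ tend to infinity, so infinitely many of them are distinct up to congruence and diffeomorphisms of $M$. This proves Theorem~\ref{thm:desitter}.

For $\U=\PSU_2$, the maps $F_kF_k^*$ are closed \cmcone{} surfaces with holonomy $\rho$. Before the reparametrization, their metrics divided by $t_k^2$ converge to the Riemannian metric $(1+|g_{s_0}|^2)^2|Q/dg_{s_0}|^2$, by \eqref{eq:forms}. Hence the areas tend to infinity, $\kappa=O(1/t_k)$ uniformly, and the conformal types converge to that of $X$.

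By Proposition~\ref{prop:generic}, this applies to a sequence of surfaces $X^{(1)},X^{(2)},\dots$ which is dense in moduli space. For each $j$ choose one closed \cmcone{} surface with holonomy $\rho$, area greater than $j$, $\kappa<1/j$, and conformal type within Teichm\"uller distance $1/j$ of $X^{(j)}$. This sequence has properties (1)--(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
Write $N=\Gamma\backslash H^3$. Since $N$ is aspherical, homotopy classes of maps $M\to N$ correspond to conjugacy classes of homomorphisms $\rho\colon\pi_1(M)\to\Gamma$. The group $\Gamma$ lifts to $\SL_2\C$, because the oriented $3$-manifold $N$ has a spin structure. A torsion-free discrete subgroup of $\PSL_2\C$ is elementary if and only if it is abelian. So the first two assertions follow from Theorem~\ref{thm:main}.

Now let $N$ be closed, and let $f_k\colon M\to N$ be \cmcone{} immersions with areas $A_k\to\infty$. Identify the oriented frame bundle of $N$ with $\Gamma\backslash\PSL_2\C$. Let $m_k$ be the probability measure uniformly distributed on the frames $(v_1,v_2,\nu)$ along $f_k$, where $\nu$ is the mean curvature vector.

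For $i=1,2$, move such a frame along the geodesic of the surface in the direction $v_i$, keeping $v_1$ and $v_2$ parallel in the surface. This flow preserves $m_k$ by Liouville's theorem. In the left-invariant trivialization, its generator is an affine function of the matrix of the second fundamental form. When this matrix is the identity, as on a horosphere, the two generators are a basis $Y_1,Y_2$ of the Lie algebra of a maximal unipotent subgroup. So for every smooth function $h$ on the frame bundle,
\[
 \Bigl|\int Y_ih\,dm_k\Bigr|\le\frac{C_h}{A_k}\int_M\kappa\,dA
 \le C_h\Bigl(\frac{4\pi(\gamma-1)}{A_k}\Bigr)^{1/2}\longrightarrow0 .
\]
Here we used the Gauss--Bonnet formula $\int\kappa^2\,dA=4\pi(\gamma-1)$. Every weak limit of the $m_k$ is therefore invariant under this unipotent subgroup. On a compact quotient of $\PSL_2\C$, the only such probability measure is the Haar measure \cite{Ve}. Hence $m_k$ converges to it, and we project to the unit tangent bundle.
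\end{proof}

\begin{remark}
Elementary holonomy does occur in de Sitter space.\label{rem:dual} Apply the construction with $\U=\PSU_2$ to a Fuchsian representation $\rho$ in $\PSU_{1,1}$. Then $F^{-1}$ is a null immersion with non-constant secondary Gauss map $F\star g$, and $F^{-1}\circ\tau=\sigma(\tau)F^{-1}\rho(\tau)^{-1}$. Its projection to $S^3_1$ is a closed \cmcone{} face of genus $\gamma$ whose holonomy $\sigma$ lies in $\PSU_2$. In particular its image is bounded. By Lemma~\ref{lem:nonelem} this has no counterpart in $H^3$.
\end{remark}

\begin{problem*}
Which elementary representations are holonomies of closed \cmcone{} faces of a given genus?
\end{problem*}

\appendix
\section{Jacobi functions of branched coverings}\label{app:jacobi}

The following result is due to Montiel and Ros \cite{MR}. We include a proof for completeness.

\begin{lemma}\label{lem:MR}
Let $g$ be a non-constant holomorphic map from a compact Riemann surface $X'$ to the unit sphere in $\R^3$, with all branch values on the equator $\mathcal C=\{x_3=0\}$. Let $u$ be a smooth real function on $X'$ which satisfies $\Delta u+2u=0$ for the pulled-back metric, away from the branch points. Then on each component of $X'\setminus g^{-1}(\mathcal C)$, the function $u$ is the pull-back of a linear function.
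\end{lemma}

\begin{proof}
Each component $\Omega$ is an unbranched covering of an open hemisphere, so $g$ identifies it with that hemisphere. Put
\[
 I_\Omega(u,v)=\int_\Omega\bigl(\langle\nabla u,\nabla v\rangle-2uv\bigr)\,dA .
\]
The Dirichlet integral is conformally invariant. Hence $u\in H^1(\Omega)$, and integration by parts on $X'$ gives $\sum_\Omega I_\Omega(u,u)=0$.

The average of $u$ under rotations about the $x_3$-axis is a rotationally symmetric solution on $\Omega$ which is regular at the pole. So it equals $cx_3$ for a constant $c$, and $v=u-cx_3$ has mean zero. Both $u$ and $x_3$ solve the equation, and $x_3\in H^1_0(\Omega)$. Therefore $I_\Omega(u,x_3)=I_\Omega(x_3,x_3)=0$, and $I_\Omega(u,u)=I_\Omega(v,v)$.

The first positive Neumann eigenvalue of a hemisphere is $2$, with eigenfunctions $x_1$ and $x_2$. So $I_\Omega(v,v)\ge0$, with equality only if $v$ is a combination of $x_1$ and $x_2$. Since the sum over all $\Omega$ vanishes, equality holds for each of them.
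\end{proof}

\end{document}
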